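\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\p}{\parallel}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ricci Curvature and \\ the Log-Sobolev Inequality on Loop Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
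\maketitle

\begin{abstract}
We prove that the Brownian bridge measure on the based loop space of a closed simply connected manifold with positive Ricci curvature satisfies the log-Sobolev inequality, with no potential term. It is enough that the integral of the Ricci curvature along every geodesic ray is $+\infty$, which is the hypothesis in Ambrose's version of the Myers theorem. If the holonomy group is $SO(n)$, as it is for generic metrics and for all metrics on $S^2$, we prove that this condition is also necessary. The main tool is a Bochner inequality for the drift of a measure on loop space, which rests on the martingale calculus of Haslhofer and Naber.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to identify the curvature condition that governs the log-Sobolev inequality on loop space. On path space, the sharp form of this inequality is equivalent to a two-sided Ricci bound. On loop space, the relevant condition turns out to be positivity of the Ricci curvature on average along geodesics.

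\subsection{Background on Path Space and Loop Space}

\noindent\textbf{Path space.}
Let $(M^n,g)$ be a closed Riemannian manifold, $n\geq 2$. The Wiener measure on the space of paths starting at $o\in M$ satisfies a Poincar\'e inequality \cite{Fang} and a log-Sobolev inequality \cite{AE,Hsu97,CHL}, with constants that depend only on the time horizon and on a bound for $|\Ric|$. Naber \cite{Naber} showed that sharp versions of these inequalities characterize bounded Ricci curvature. Haslhofer and Naber \cite{HN} traced them back to an evolution equation for the parallel gradient $\nabla^\p_s$ of a martingale, and to the resulting Bochner formula.

\medskip
\noindent\textbf{Loop space.}
Now pin the paths at both ends. Let $\mu=\mu_{o,T}$ be the law of the Brownian bridge from $o$ to $o$ in time $T$. Only variations that vanish at both ends are allowed, so the natural gradient and Dirichlet form \cite{DR} are
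\begin{equation}\label{e:form}
\nabla^\circ_sF=\nabla^\p_sF-\frac1T\int_0^T\nabla^\p_rF\,dr,\qquad \cE(F)=\int\!\!\int_0^T|\nabla^\circ_sF|^2\,ds\,d\mu .
\end{equation}
Write $\Ent_\mu(G)=\int G\log G\,d\mu-\int G\,d\mu\,\log\int G\,d\mu$. The following problem goes back to the work of Gross \cite{Gross} on loop groups.

\medskip
\emph{For which $M$ does the inequality $\Ent_\mu(F^2)\leq C\,\cE(F)$ hold on loop space?}
\medskip

Clearly $M$ must be simply connected. Gross \cite{Gross}, for groups, and Gong--Ma \cite{GM}, for closed manifolds, proved the inequality with an added term $\int VF^2d\mu$, where $V$ is an unbounded potential. Eberle \cite{Eberle} showed that even the Poincar\'e inequality can fail on simply connected closed manifolds, when there is a closed geodesic in a negatively curved region. On hyperbolic space the Poincar\'e inequality holds \cite{CLW10}, but the log-Sobolev inequality fails \cite{Hyp}. For general manifolds with $\Ric>0$, Chen--Li--Wu \cite{CLW11} proved a weak Poincar\'e inequality. The log-Sobolev inequality for round spheres is the subject of the very recent preprint \cite{Sph}.

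\subsection{Characterization of the Log-Sobolev Inequality}

Following \cite{Ambrose}, we say that $M$ satisfies the \emph{Ambrose condition} if
\begin{equation}\label{e:ambrose}
\lim_{\ell\to\infty}\int_0^\ell\Ric(\dot\gamma,\dot\gamma)\,ds=+\infty\qquad\text{for every unit speed geodesic }\gamma .
\end{equation}

\begin{theorem}[Log-Sobolev inequality on loop space]\label{t:lsi}
Let $M$ be closed and simply connected. Suppose that $\Ric>0$, or more generally that \eqref{e:ambrose} holds. Then for all $o\in M$ and $T>0$ there is $C<\infty$ such that
\begin{equation}\label{e:lsi}
\Ent_\mu(F^2)\leq C\,\cE(F)\qquad\text{for all }F\text{ in the domain of }\cE .
\end{equation}
\end{theorem}

For generic metrics this cannot be improved.

\begin{theorem}[Characterization]\label{t:char}
Let $M^n$ be closed and simply connected, with holonomy group $SO(n)$, $G_2$ or $Spin(7)$. Then the following are equivalent:
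\begin{enumerate}[({L}1)]
\item The Ricci curvature satisfies the Ambrose condition \eqref{e:ambrose}.
\item The log-Sobolev inequality \eqref{e:lsi} holds for all $o\in M$ and $T>0$.
\item For some $o\in M$, $T>0$ and $C<\infty$ the defective inequality
\begin{equation}\label{e:def}
\Ent_\mu(F^2)\leq C\,\cE(F)+C\int F^2d\mu
\end{equation}
holds for all $F$ in the domain of $\cE$.
\end{enumerate}
\end{theorem}

Here is the intuition. A measure concentrated near a geodesic loop of large length $L$ has entropy of order $L^2$. The second variation of energy, summed over slowly varying parallel fields, is of order $-L^2$ times the mean Ricci curvature along the loop. If the mean is positive, then holding the measure in place costs Dirichlet energy of order $L^2$, which is exactly what \eqref{e:lsi} requires.

\subsection{Bochner Inequality for the Drift}\label{ss:drift}

Let $\nu=G\mu$ be a probability measure, where $G$ is a positive cylinder function. Its entropy and Fisher information are
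\[
\cH=\int\log G\,d\nu,\qquad I=\int\!\!\int_0^T|\nabla_s^\circ\log G|^2\,ds\,d\nu=4\cE(\sqrt G).
\]
Under $\nu$ the antidevelopment $b$ of the path satisfies $db=dW+u\,dt$, where $W$ is a Brownian motion in $\R^n$ and $u$ is adapted. We call $u$ the \emph{drift} of $\nu$. We write $E$ for the expectation under $\nu$, and put $\tau=T-t$ and $\|\psi\|^2=E\int_0^T|\psi_t|^2dt$.

Up to an error controlled by $I$, the drift is a martingale damped by the Ricci curvature.

\begin{theorem}[Evolution of the drift]\label{t:drift}
There are adapted processes $y,w,H$ such that $u=y+w$, $\|w\|^2\leq I$, and
\begin{equation}\label{e:dy}
dy=H\,dW+\tfrac12\Ric(u)\,dt\qquad\text{on }[0,T).
\end{equation}
\end{theorem}

The matrix $H$ plays the role of a Hessian in the following inequality, which holds on every closed manifold.

\begin{theorem}[Bochner inequality on loop space]\label{t:bochner}
Let $0<\delta\leq1$, and let $\phi\geq0$ be a $1$-Lipschitz function on $\R$ supported in a closed interval of length at most $\delta$ contained in $[0,T)$. Then, with $C=C(M)$,
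\begin{equation}\label{e:bochner}
\tfrac18\|\phi H\|^2+E\int_0^T\phi^2\,\Ric(y,y)\,dt\leq C\big(\delta\|\phi y\|^2+1+I\big).
\end{equation}
\end{theorem}

In the Myers theorem, positive Ricci curvature bounds the length of a stable geodesic. Here it bounds the kinetic energy of a measure with little information.

\begin{theorem}[Myers estimate]\label{t:myers}
If \eqref{e:ambrose} holds, then $\|\tau u\|^2\leq C(M,T)(1+I)$.
\end{theorem}

The weight $\tau$ degenerates at the time when the loop has to close. We recover what is lost there from the time reversal $\tilde\nu$ of $\nu$ and its drift $\tilde u$. The norm of $\tilde u$ is taken with respect to $\tilde\nu$.

\begin{theorem}[Entropy estimate]\label{t:entropy}
On every closed manifold,
\[
\cH\leq C(M,T)\big(1+I+\|\tau u\|^2+\|\tau\tilde u\|^2\big).
\]
\end{theorem}

Several ingredients come from earlier work. The expression of entropy through a drift is due to F\"ollmer \cite{Follmer}, and Lehec \cite{Lehec} used it for functional inequalities. Second variations on path space, traced over parallel fields with a common profile $\phi$, appear in the differential Harnack inequalities of Haslhofer--Kopfer--Naber \cite{HKN}. Hardy's inequality at the pinned endpoint is used in \cite{GM,Aida00}. Testing with loops that wind many times around a fixed closed curve is Eberle's idea \cite{Eberle}.

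\subsection{Applications}

\noindent\textbf{Positive curvature.}
If $\Ric+\nabla^2\varphi>0$ for some smooth function $\varphi$, then \eqref{e:ambrose} holds, because the integral of $\nabla^2\varphi(\dot\gamma,\dot\gamma)$ along a geodesic is bounded. Theorem \ref{t:lsi} and Gross's hypercontractivity theorem thus give the following.

\begin{corollary}
Let $M$ be closed and simply connected. Suppose it is an Einstein manifold with positive constant, a symmetric space, or a gradient shrinking Ricci soliton. Then \eqref{e:lsi} holds, and the Ornstein--Uhlenbeck semigroup on loop space is hypercontractive.
\end{corollary}

\noindent\textbf{Surfaces and Ricci flat manifolds.}
Every metric on $S^2$ has holonomy $SO(2)$, and metrics with holonomy $G_2$ or $Spin(7)$ are Ricci flat. Theorem \ref{t:char} therefore gives the following.

\begin{corollary}
For a metric on $S^2$, \eqref{e:lsi} holds if and only if the integral of the Gauss curvature along every geodesic ray is $+\infty$. On a closed simply connected manifold with holonomy $G_2$ or $Spin(7)$, \eqref{e:lsi} fails for all $o$ and $T$.
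\end{corollary}

So nonnegative curvature is not enough, as a cylinder with two convex caps shows. The second statement contrasts with path space, where Ricci flat manifolds satisfy the Gaussian log-Sobolev inequality \cite{Naber}.

\begin{remark}
We do not prove necessity of \eqref{e:ambrose} for the other holonomy groups, and the constant in \eqref{e:lsi} is not effective. Our gradient is always defined by Levi-Civita parallel transport. On Lie groups it differs from the gradient defined by group translations in \cite{Gross}, about which we make no claim.
\end{remark}

Section \ref{s:prelim} collects the results we quote. Section \ref{s:evol} contains the proofs of Theorems \ref{t:drift} and \ref{t:bochner}. In Section \ref{s:lsi} we prove Theorems \ref{t:myers}, \ref{t:entropy} and \ref{t:lsi}. Section \ref{s:converse} proves the converse implication in Theorem \ref{t:char}.

\section{Preliminaries}\label{s:prelim}

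\subsection{Brownian motion and parallel gradient}

Let $\Gamma$ be the law of Brownian motion $X_t$ starting at $o$, with generator $\frac12\Delta$, heat kernel $p_t$ and filtration $\Sigma_t$. Let $U_t:\R^n\to T_{X_t}M$ be the horizontal lift starting at a fixed orthonormal frame $U_0$, and let $b_t=\int_0^tU_s^{-1}\circ dX_s$. Tensors at $X_t$ are always expressed in the frame $U_t$. Our conventions are $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$ and $\Ric(v)=\sum_iR(v,e_i)e_i$.

A cylinder function is a function $F=f(X_{t_1},\dots,X_{t_k})$ with $f$ smooth. Its parallel gradient is
\[
\nabla_s^\p F=\sum_{t_j\geq s}U_{t_j}^{-1}\nabla^{(j)}f .
\]
Let $F_t=E^\Gamma[F\,|\,\Sigma_t]$. The martingale representation theorem and the evolution equation for the parallel gradient in \cite{HN} give
\begin{equation}\label{e:HN}
dF_t=\langle\nabla_t^\p F_t,db_t\rangle,\qquad
\nabla_s^\p F_s=E^\Gamma\Big[\nabla_s^\p F-\tfrac12\int_s^\infty\Ric(\nabla_t^\p F_t)\,dt\,\Big|\,\Sigma_s\Big].
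\end{equation}

\subsection{Integration by parts}

Let $h:[0,\infty)\to\R^n$ be deterministic and Lipschitz, with compact support and $h_0=0$. Let $D_h$ be the derivative along the vector field $U_th_t$. Then $D_hF=\int\langle\nabla^\p_sF,\dot h_s\rangle\,ds$ for cylinder functions. By \cite{Driver}, see also \cite[Chapter 8]{Hsu},
\begin{gather}
D_hb_t=h_t-\int_0^t\theta_s\circ db_s,\qquad \theta_s=\int_0^sR(\circ\, db_r,h_r),\label{e:Db}\\
E^\Gamma[D_h\Phi]=E^\Gamma\Big[\Phi\int\langle\dot h+\tfrac12\Ric(h),db\rangle\Big].\label{e:ibp}
\end{gather}
We only need \eqref{e:ibp} when $\Phi$ is the product of a cylinder function and the Wiener integral $\int\langle\dot h,db\rangle$.

\subsection{Brownian bridge and time reversal}\label{ss:bridge}

For $t<T$ the measure $\mu$ has density $p_{T-t}(X_t,o)/p_T(o,o)$ with respect to $\Gamma$ on $\Sigma_t$. Cylinder functions on loop space have their times in $(0,T)$. The form \eqref{e:form} is closable on them \cite{DR}, and $\cE$ also denotes the closure. For $t\leq T$ we have the standard estimates \cite[Chapter 5]{Hsu}
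\begin{equation}\label{e:heat}
p_t(x,o)\geq C^{-1}t^{-n/2}e^{-Cd(x,o)^2/t},\qquad|\nabla\log p_t(x,o)|\leq C\big(d(x,o)/t+t^{-1/2}\big).
\end{equation}

The measure $\mu$ is invariant under the reversal $\tilde X_t=X_{T-t}$. For $0<s<t<T$, the parallel transport $U_tU_s^{-1}$ and the number $|b_t-b_s|$ are limits in probability of the same quantities for inscribed geodesic polygons. Hence reversal inverts the former and preserves the latter. Since
\[
\int_0^T|\nabla_s^\circ F|^2ds=\sum_{i,j}\Big(t_i\wedge t_j-\frac{t_it_j}{T}\Big)\langle U_{t_i}^{-1}\nabla^{(i)}f,U_{t_j}^{-1}\nabla^{(j)}f\rangle,
\]
the measures $\nu$ and $\tilde\nu$ have the same Fisher information.

\subsection{Removing the defect}

Aida \cite{Aida98}, see also \cite{Aida00b}, proved that $\cE$ is irreducible if $M$ is closed and simply connected. This means that $\cE(F)=0$ only for constant $F$. For an irreducible conservative symmetric Dirichlet form on a probability space, a defective log-Sobolev inequality implies one without defect. This is a theorem of Wang \cite{Wang}, following Miclo \cite{Miclo}. Together they give:

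\begin{proposition}\label{p:tight}
If $M$ is closed and simply connected, then \eqref{e:def} implies \eqref{e:lsi}, possibly with a larger constant.
\end{proposition}

\subsection{The Ambrose condition}

We view functions on $TM$ as functions $\chi(U,y)$ of a frame $U$ and a vector $y\in\R^n$. Let $\nabla$ denote horizontal derivatives in $U$ and $\partial$ derivatives in $y$. Then $\mathcal X=\sum y^i\nabla_i$ generates the geodesic flow.

\begin{lemma}\label{l:chi}
If \eqref{e:ambrose} holds, there are $c,C>0$ such that for every $\Lambda\geq1$ there is a smooth function $\chi$ on $TM$ with
\begin{gather*}
\Ric(y,y)+\mathcal X\chi\geq c|y|^2-C\Lambda^2,\\
|\chi|+|\nabla\chi|+|\nabla^2\chi|\leq C|y|,\qquad|\partial\chi|+|\nabla\partial\chi|\leq C,\qquad|\partial^2\chi|\leq C/\Lambda .
\end{gather*}
\end{lemma}

\begin{proof}
For a unit vector $v$, let $\varrho(v,s)=\Ric(\dot\gamma_v(s),\dot\gamma_v(s))$. By \eqref{e:ambrose} and compactness there is $\ell_0$ such that for every $v$ we have $\int_0^{l}\varrho(v,s)\,ds>1$ for some $l\leq\ell_0$. Concatenating such intervals, we find $\ell,c>0$ with $\frac1\ell\int_0^\ell\varrho(v,s)\,ds\geq c$ for all $v$. The function $\chi_0(v)=\int_0^\ell(1-s/\ell)\varrho(v,s)\,ds$ satisfies
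\[
\Ric(v,v)+\mathcal X\chi_0(v)=\frac1\ell\int_0^\ell\varrho(v,s)\,ds\geq c.
\]
Put $\chi(v)=\psi(|v|/\Lambda)\,|v|\,\chi_0(v/|v|)$, where $\psi$ is smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $\mathcal X|v|=0$, the assertions follow by homogeneity.
\end{proof}

\section{Evolution equations on loop space and Bochner inequality}\label{s:evol}

Let $\nu=G\mu$ be as in Section \ref{ss:drift}, and write $E_t=E[\,\cdot\,|\,\Sigma_t]$. Let $S<T$ be larger than all the times on which $G$ depends. The density of $\nu$ with respect to $\Gamma$ on $\Sigma_S$ is the positive cylinder function
\begin{equation}\label{e:rho}
\rho=G\,p_{T-S}(X_S,o)/p_T(o,o).
\end{equation}
Let $\rho_t$ be the $\Gamma$-martingale induced by $\rho$. By \eqref{e:HN} and Girsanov's theorem, the drift is $u_t=\nabla_t^\p\log\rho_t$, which is bounded on $[0,S]$. For $t$ close to $T$ we have $u_t=\nabla\log p_{T-t}(X_t,o)$. Since $G$ is bounded and $\int d(X_t,o)^2d\mu\leq C\tau$, it follows from \eqref{e:heat} that $E\int_0^T|u|\,dt<\infty$.

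\subsection{Proof of Theorem \ref{t:drift}}

Put $\eta_s=\nabla_s^\circ\log G$, $w_s=E_s[\eta_s]$ and $y=u-w$. Then $\|w\|^2\leq I$ by Jensen's inequality. Apply the second formula in \eqref{e:HN} to $\rho$ and divide by $\rho_s$. This gives
\[
u_s=E_s\Big[\nabla_s^\p\log\rho-\tfrac12\int_s^S\Ric(u)\,dt\Big].
\]
By \eqref{e:rho}, the bounded random vector $\varpi=\nabla_s^\p\log\rho-\eta_s$ does not depend on $s\in(0,S)$. Hence
\[
y_s-\tfrac12\int_0^s\Ric(u)\,dt=E_s\Big[\varpi-\tfrac12\int_0^S\Ric(u)\,dt\Big]
\]
is a bounded martingale on $[0,S]$. The martingale representation property is preserved by an equivalent change of measure. So this martingale has the form $y_0+\int H\,dW$, with $E\int_0^S|H|^2dt<\infty$. As $S$ can be taken arbitrarily close to $T$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{t:bochner}}

Note that $\phi\leq\delta$. Take $S$ beyond the support of $\phi$, and abbreviate
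\begin{equation}\label{e:R}
\cR=\delta\|\phi y\|^2+1+I .
\end{equation}
Define
\[
Z=\int\dot\phi\,db,\quad Z'=\tfrac12\int\phi\,\Ric(db),\quad Y=\int\dot\phi\,\eta\,dt,\quad A_t=\int_0^t\phi\,\Ric(\circ\,db).
\]
By the contracted Bianchi identity,
\[
dA=\phi\,\Ric(db)+\tfrac14\phi\,\nabla\Scal\,dt .
\]
Since $db=dW+(y+w)dt$, the Ito isometry and Cauchy--Schwarz give
\begin{equation}\label{e:small}
\delta\|\phi u\|^2+E|Y|^2+E|Z'|^2+\sup_tE|A_t|^2\leq C\cR .
\end{equation}

\noindent\emph{Step 1: the traced second variation.} Let $h_i=\phi e_i$. Since $\int\dot\phi=0$, we have $D_{h_i}\log\rho=Y^i$. Use \eqref{e:Db} and the identity $-\sum_i\langle e_i,R(v,e_i)v'\rangle=\Ric(v,v')$. The full curvature tensor drops out of the trace, and we get
\begin{align*}
\sum_iD_{h_i}Z^i&=n\int\dot\phi^2dt+\int\dot\phi\,\langle A,\circ\,db\rangle\\
&=\int\big(n\dot\phi^2+\tfrac12\phi\dot\phi\,\Scal\big)dt+\int\dot\phi\,\langle A,db\rangle .
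\end{align*}
Now apply \eqref{e:ibp} with $h=h_i$ and $\Phi=\rho Z^i$, and sum over $i$. The result is
\[
E|Z|^2=E\langle Z,Y-Z'\rangle+E\int\big(n\dot\phi^2+\tfrac12\phi\dot\phi\,\Scal\big)dt+E\int\dot\phi\,\langle A,y+w\rangle\,dt .
\]
By \eqref{e:small} this implies
\begin{equation}\label{e:step1}
\tfrac12E|Z|^2\leq C\cR+E\int\dot\phi\,\langle A,y\rangle\,dt .
\end{equation}

\noindent\emph{Step 2: the Ricci term.} By \eqref{e:dy} and the Ito formula for $\phi\langle A,y\rangle$, the last term in \eqref{e:step1} equals
\[
-E\int\Big(\phi^2\Ric(y+w,y)+\tfrac14\phi^2\langle\nabla\Scal,y\rangle+\tfrac12\phi\,\Ric(A,u)+\phi^2\,\mathrm{tr}(\Ric\,H)\Big)dt .
\]
We have $E\int\phi^2(|w|+1)|y|\,dt\leq\delta(\sqrt I+1)\|\phi y\|\leq C\cR$. Moreover, by \eqref{e:small},
\[
E\int\phi|A||u|\,dt\leq\sup_t\big(E|A_t|^2\big)^{1/2}\,\delta^{1/2}\|\phi u\|\leq C\cR .
\]
Therefore
\begin{equation}\label{e:step2}
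\tfrac12E|Z|^2+E\int\phi^2\Ric(y,y)\,dt\leq C\cR+C\|\phi H\| .
\end{equation}

\noindent\emph{Step 3: the Hessian term.} Integrating $\int\dot\phi\,y\,dt$ by parts with \eqref{e:dy} gives
\[
Z=-\int\phi H\,dW+\int\dot\phi\,dW+\int\dot\phi\,w\,dt-\tfrac12\int\phi\,\Ric(u)\,dt .
\]
Thus $\|\phi H\|^2\leq2E|Z|^2+C\cR$. Inserting this into \eqref{e:step2} and absorbing the term $C\|\phi H\|$ proves \eqref{e:bochner}. \qed

\section{The log-Sobolev inequality}\label{s:lsi}

\subsection{Proof of Theorem \ref{t:myers}}

Let $\delta\leq\min(1,T)$, let $S\in(T-\delta/4,T)$, and put $\phi(t)=\min(t-T+\delta,\,S-t)_+$. Let $\cR$ be as in \eqref{e:R} and $\chi$ as in Lemma \ref{l:chi}. The Ito formula for $\phi^2\chi(U_t,y_t)$ gives
\begin{multline*}
0=E\int\Big[2\phi\dot\phi\,\chi+\phi^2\Big(\mathcal X\chi+\langle w,\nabla\chi\rangle+\tfrac12\sum_j\nabla_j\nabla_j\chi+\tfrac12\partial\chi(\Ric(u))\\
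+\sum_j\nabla_j\partial\chi(He_j)+\tfrac12\sum_j\partial^2\chi(He_j,He_j)\Big)\Big]dt .
\end{multline*}
We have $E\int\phi|\dot\phi||y|\,dt\leq\delta^{1/2}\|\phi y\|\leq\cR$. With the bounds of Lemma \ref{l:chi} we obtain
\[
E\int\phi^2\,\mathcal X\chi\,dt\leq C\big(\cR+\|\phi H\|+\Lambda^{-1}\|\phi H\|^2\big).
\]
Adding this to \eqref{e:bochner} yields
\[
\tfrac18\|\phi H\|^2+c\|\phi y\|^2\leq C\big(\delta\|\phi y\|^2+1+I+\Lambda^2+\|\phi H\|+\Lambda^{-1}\|\phi H\|^2\big),
\]
where $c$ and $C$ depend only on $M$. Fix $\Lambda$ large and $\delta$ small. Since $\|\phi y\|$ and $\|\phi H\|$ are finite, we conclude that $\|\phi y\|^2\leq C(1+I)$. Letting $S\to T$ gives
\begin{equation}\label{e:late}
E\int_{T-\delta/2}^T\tau^2|y|^2dt\leq C(1+I).
\end{equation}

It remains to treat the earlier times. By \eqref{e:dy},
\[
\tfrac{d}{dt}E|y_t|^2=E|H_t|^2+E\,\Ric(u_t,y_t)\geq-CE|y_t|^2-CE|w_t|^2 .
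\]
So Gronwall's lemma gives $E|y_t|^2\leq C(E|y_{t'}|^2+I)$ for $t\leq t'<T$. For $t\leq T-\delta/2$, average over $t'\in[T-\delta/2,T-\delta/4]$ and use \eqref{e:late}. This gives $E|y_t|^2\leq C(1+I)$. Since $u=y+w$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{t:entropy}}

Put $\cB=1+I+\|\tau u\|^2+\|\tau\tilde u\|^2$. We may assume that $\cB$ is finite. Let $r$ be a smooth nonnegative function on $M$ that equals $\frac12d(o,\cdot)^2$ near $o$. Write $d=d(o,X_t)$ and $\xi_t=\nabla r(X_t)$. On all of $M$ we have
\begin{equation}\label{e:r}
|\nabla^2r-\Id|\leq Cd^2,\qquad\big||\nabla r|^2-2r\big|\leq Cd^4 .
\end{equation}
We compare $u$ with the approximate bridge drift $-\xi/\tau$, and set $v=u+\xi/\tau$. This avoids any use of the Hessian of the heat kernel.

\medskip
\noindent\emph{Step 1: entropy in terms of $v$.} Let $f=-\frac n2\log\tau-r/\tau$, so that $\nabla f=-\xi/\tau$. By \eqref{e:r}, the function
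\[
q=\partial_tf+\tfrac12\Delta f+\tfrac12|\nabla f|^2=\frac{n-\Delta r}{2\tau}+\frac{|\nabla r|^2-2r}{2\tau^2}
\]
satisfies $|q|\leq C(1+d^4/\tau^2)$. For $\rho$ as in \eqref{e:rho} we have $E\log\rho=\frac12E\int_0^S|u|^2dt$. Together with the Ito formula for $f$ this gives
\[
\cH=E\int_0^S\big(\tfrac12|v|^2-q\big)dt+E\big[f(S,X_S)-\log p_{T-S}(X_S,o)\big]-f(0,o)+\log p_T(o,o).
\]
By \eqref{e:heat}, the bracket is at most $C+Cd(o,X_S)^2/(T-S)$. After the last time on which $G$ depends, the path is a Brownian bridge to $o$. Hence $E\,d(o,X_S)^2/(T-S)\to n$ as $S\to T$, and we obtain
\begin{equation}\label{e:ent1}
\cH\leq\tfrac12\|v\|^2+C+CE\int_0^T\frac{d^4}{\tau^2}\,dt .
\end{equation}

\noindent\emph{Step 2: Hardy's inequality.} For a process $\psi$ put $\cA\psi(t)=\frac1\tau E_t\int_t^T|\psi_s|\,ds$. The inequalities of Jensen and Hardy give $\|\cA\psi\|\leq2\|\psi\|$. By Theorem \ref{t:drift}, for $t<t'\leq T$,
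\begin{equation}\label{e:mean}
E_t\int_t^{t'}u_s\,ds=(t'-t)\,y_t+E_t\int_t^{t'}\Big(w_s+\tfrac12(t'-s)\Ric(u_s)\Big)ds .
\end{equation}
Since $\xi_T=0$, the Ito formula gives
\[
-\xi_t=E_t\int_t^T\big(\nabla^2r(u)+\tfrac12\Delta\nabla r\big)\,ds.
\]
Combining this with \eqref{e:r} and with \eqref{e:mean} for $t'=T$, we find
\[
|v|\leq|w|+C\cA\big(|w|+\tau|u|+d^2|u|+1\big).
\]
Hence
\begin{equation}\label{e:ent2}
\|v\|^2\leq C\cB+C\|d^2u\|^2 .
\end{equation}

Next let $\beta_t=|b_{t+\tau/2}-b_t|$. For $t'=t+\tau/2$ the left hand side of \eqref{e:mean} is $E_t[b_{t'}-b_t]$. Therefore
\[
|u_t|\leq\frac2\tau E_t[\beta_t]+|w_t|+C\cA\big(|w|+\tau|u|\big)(t).
\]
On $[T/2,T]$ we multiply this by $d^2$, which is bounded and $\Sigma_t$-measurable. On $[0,T/2]$ we just use $d^2|u|\leq C\tau|u|$. Together with \eqref{e:ent1} and \eqref{e:ent2} this shows that
\begin{equation}\label{e:ent3}
\cH\leq C\cB+CE\int_{T/2}^T\frac{d^4(1+\beta^2)}{\tau^2}\,dt .
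\end{equation}

\noindent\emph{Step 3: time reversal.} The last integrand is a functional of the path alone, so we may estimate it from the other end. The antidevelopment of $\tilde X$ satisfies $d\tilde b=d\tilde W+\tilde u\,ds$. Put $m_\tau=\int_0^\tau|\tilde u|\,ds$. By Hardy's inequality,
\begin{equation}\label{e:m}
E\int_0^{T/2}\frac{m_\tau^2}{\tau^2}\,d\tau\leq4E\int_0^{T/2}|\tilde u|^2ds\leq C\cB .
\end{equation}
By Section \ref{ss:bridge} we have $\beta_t=|\tilde b_\tau-\tilde b_{\tau/2}|\leq|\tilde W_\tau-\tilde W_{\tau/2}|+m_\tau$.

Embed $M$ isometrically in a Euclidean space and apply the Ito formula to $\tilde X$. This gives $d\leq C(|N_\tau|+\tau+m_\tau)$, where $N$ is a martingale with quadratic variation at most $n\tau$. Since $d$ is bounded, it follows that $d^4\leq C(|N_\tau|^4+\tau^2+m_\tau^2)$. Using the boundedness of $d$ again,
\[
d^4(1+\beta^2)\leq C\big(d^4+|\tilde W_\tau-\tilde W_{\tau/2}|^4+m_\tau^2\big).
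\]
Thus $E[d^4(1+\beta^2)]\leq C(\tau^2+Em_\tau^2)$. Now \eqref{e:ent3} and \eqref{e:m} give $\cH\leq C\cB$. \qed

\subsection{Proof of Theorem \ref{t:lsi}}

The measures $\nu$ and $\tilde\nu$ have the same Fisher information. We apply Theorem \ref{t:myers} to both and insert the result into Theorem \ref{t:entropy}. This gives $\cH\leq C(1+I)$.

Given a cylinder function $F$, take $G$ proportional to $F^2+\eps$ and let $\eps\to0$. This proves \eqref{e:def} for cylinder functions, and hence on the domain of $\cE$. Proposition \ref{p:tight} finishes the proof. \qed

\section{Proof of the converse implication}\label{s:converse}

Theorem \ref{t:lsi} shows $(L1)\Rightarrow(L2)$, and $(L2)\Rightarrow(L3)$ is trivial. To prove $(L3)\Rightarrow(L1)$, suppose that \eqref{e:ambrose} fails. After rescaling the metric we may assume $T=1$. For every small $\eps>0$ we will construct measures $\nu=G\mu$ and numbers $L\to\infty$ with
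\begin{equation}\label{e:goal}
\cH\geq L^2/5,\qquad I\leq\big(C_M\,\eps+o(1)\big)L^2,
\end{equation}
where $C_M$ depends only on $M$. For $\eps$ small this contradicts \eqref{e:def}.

The measures follow a long loop at speed $L$. Its geodesic pieces may have conjugate points, so we confine the path very tightly to it. We then randomize the center of confinement on longer time scales, which cancels the leading part of the information.

\subsection{A loop that is almost a geodesic}

Let $\Pi$ be the orthogonal projection of $\R^n$ onto $e_1^\perp$.

\begin{lemma}\label{l:loop}
For every $\eps\in(0,1)$ there are $\kappa\in[0,C_M]$ and a piecewise smooth loop $\sigma:[0,\ell]\to M$ at $o$, with $|\dot\sigma|\leq1$ and trivial holonomy, such that the following holds. Express the velocity $\bt$ of $\sigma$ and the curvature in the parallel frame starting at $U_0$. Denote averages over $[0,\ell]$ by a bar, and put $\Omega(v)=\overline{R(v,\bt)}\in\mathfrak{so}(n)$. Then
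\begin{equation}\label{e:loop}
\overline{|\bt-e_1|}\leq\eps^2,\qquad|\Omega(v)e_1+\kappa\Pi v|\leq\eps^2|v|,\qquad\big|\overline{\Ric(\bt)}+(n-1)\kappa e_1\big|\leq\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the holonomy bundle through $U_0$. In a compact holonomy group, all elements are realized by loops of uniformly bounded length \cite{Wilkins}. So there is $D<\infty$ such that any two frames in $\mathcal P$ are related by parallel transport along a piecewise smooth curve of speed at most one and duration at most $D$.

Each of the groups $SO(n)$, $G_2$, $Spin(7)$ acts transitively on the unit sphere, and the stabilizer $\mathcal G$ of $e_1$ acts irreducibly on $e_1^\perp$. Since \eqref{e:ambrose} fails, there are arbitrarily long unit speed geodesic segments $\gamma$ whose Ricci integrals are uniformly bounded above. For such a segment define $\kappa'$ by requiring that $-(n-1)\kappa'$ is the mean of $\Ric(\dot\gamma,\dot\gamma)$. Then $\kappa'\geq-o(1)$ as the length tends to infinity.

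Choose a parallel frame $V$ in $\mathcal P$ along $\gamma$ with $Ve_1=\dot\gamma$. For $A\in\mathcal G$, express the curvature along $\gamma$ in the frame $VA$, and average over $\gamma$ and over Haar measure on $\mathcal G$. By irreducibility, the average of the symmetric operator $R(\cdot,e_1)e_1$ is $-\kappa'\Pi$, and the average of $\Ric(e_1)$ is $-(n-1)\kappa'e_1$. For $n=2$ this is immediate.

Approximate the Haar average by an average over finitely many $A_1,\dots,A_q$. Let $\sigma$ start with the frame $U_0$, run through $\gamma$ with each of the frames $VA_1,\dots,VA_q$ in turn, and end with the frame $U_0$. Use connecting curves as above in between. They take up a fraction at most $2D/\mathrm{length}(\gamma)$ of the time. For $\gamma$ long enough, \eqref{e:loop} holds with $\kappa=\max(\kappa',0)$.
\end{proof}

\subsection{The test measures}

Fix $\eps$, and extend $\sigma$ periodically. For a large integer $k$ put
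\[
a=k^{10+1/3},\qquad S=1-1/a,\qquad L=k^{10}\ell/S,\qquad\lambda=S/k,\qquad t_j=j\lambda .
\]
Thus $L/a$ is of order $k^{-1/3}$. The curve $c_t=\sigma(Lt)$ runs through a whole number of periods in each block $[t_j,t_{j+1})$. Let $\mathsf e_t$ be the parallel frame along $c$ starting at $U_0$. Let $L\bt_t$, $R^c_t$ and $\Ric^c_t$ be the velocity and curvature along $c$ in this frame.

Fix $r_0>0$ less than half the injectivity radius. Let $z(t,x)=\mathsf e_t^{-1}\exp_{c_t}^{-1}(x)$ for $d(x,c_t)\leq r_0$, cut off smoothly to zero for $d(x,c_t)\geq2r_0$. Let $\xi_0,\dots,\xi_{k-1}$ be independent standard Gaussian vectors in $\R^n$, and define
\[
K=\eps\,\Id+\kappa\Pi,\qquad\zeta_j=(\lambda L^2K)^{-1/2}\xi_j .
\]
Let $\pi(\zeta)$ be the density of $\zeta=(\zeta_j)$, and let $\zeta(t)=\zeta_j$ on the $j$-th block. Put
\[
f(t,x)=\langle L\bt_t+a\zeta(t),z(t,x)\rangle-\tfrac a2|z(t,x)|^2 .
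\]

Given $\zeta$, let $X$ be the diffusion with drift $u=\nabla f$ on $[0,S]$, followed by a Brownian bridge to $o$. Put $W=b-\int u\,dt$ and $H=\nabla^2f$. The conditional law of $X$ is $G^\zeta\mu$, where
\[
G^\zeta=\rho^\zeta\,\frac{p_1(o,o)}{p_{1/a}(X_S,o)},\qquad\log\rho^\zeta=\int_0^S\langle u,db\rangle-\tfrac12\int_0^S|u|^2dt .
\]
We take $G=\int G^\zeta\pi(\zeta)\,d\zeta$. In this section $E$ is the expectation under the joint law of $(\zeta,X)$, and $\zeta$ is included in the filtration at time $0$.

Let $V=\partial_tf+\frac12\Delta f+\frac12|\nabla f|^2$. By the Ito formula,
\begin{equation}\label{e:pathwise}
\log\rho^\zeta=f(S-,X_S)-f(0,o)-\sum_{0<t<S}\big(f(t+,X_t)-f(t-,X_t)\big)-\int_0^SV\,dt ,
\end{equation}
where the sum is finite. This is a concave quadratic polynomial in $\zeta$. So $G$ is an explicit Gaussian integral. It is a smooth positive function of finitely many evaluations of the path and finitely many integrals $\int_0^S\psi(t,X_t)\,dt$, with $\psi$ piecewise smooth. Approximating the integrals by Riemann sums shows that $\sqrt G$ lies in the domain of $\cE$.

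Between its jumps, $du=H\,dW+(\nabla V+\frac12\Ric(u))\,dt$. Differentiating \eqref{e:pathwise}, we thus obtain for almost every $s<S$
\begin{equation}\label{e:score}
\nabla_s^\p\log G^\zeta=\eta_s+\varpi,\qquad\eta_s=u_s-\int_0^sH\,dW-\tfrac12\int_0^s\Ric(u)\,dt .
\end{equation}
Here
\[
\varpi=\int_0^SH\,dW+\tfrac12\int_0^S\Ric(u)\,dt-\nabla\log p_{1/a}(X_S,o)
\]
does not depend on $s$, and $E|\varpi|^2\leq Ca^2$ by \eqref{e:heat}. For $s>S$ the parallel gradient of $G^\zeta$ vanishes.

\subsection{Confinement and parallel transport}

We write $Y\lesssim r$ if $\|Y\|_{L^p}\leq C_pr$ for every $p<\infty$. The constants $C_p$ may depend on $M$, $\eps$ and $\sigma$, but not on $k$ or on time variables. We denote by $\mathcal O(r)$ any quantity that is $\lesssim r$, while $O(\cdot)$ is a pointwise bound. For example, $\zeta_j\lesssim k^{1/2}/L$.

On $B_{r_0}(c_t)$ extend $\mathsf e_t$ by radial parallel transport, and let $Q_t=U_t^{-1}\mathsf e_t(X_t)\in O(n)$. If $X_t\notin B_{r_0}(c_t)$, put $Q_t=\Id$. Note that $Q_t$ is a function of the path $X$ alone. We compare it with the solution of
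\[
\tfrac d{dt}\bar Q_t=L\,\bar Q_t\,\Omega(\zeta(t)),\qquad\bar Q_0=\Id .
\]

\begin{lemma}\label{l:frame}
Let $z_t=z(t,X_t)$. For $t\in[t_j,t_{j+1})$ we have
\[
z_t\lesssim a^{-1/2},\qquad Q_t-\bar Q_t\lesssim k^{-1/3},\qquad|Q_t-Q_{t_j}|+|\bar Q_t-\bar Q_{t_j}|\lesssim k^{-1/2}.
\]
Moreover,
\begin{equation}\label{e:uH}
|u-LQ\bt|+|\Ric(u)-LQ\,\Ric^c(\bt)|+|H+a\,\Id|\lesssim a^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta$ be the first time at which $d(X_t,c_t)=r_0$, or $S$ if there is none. If $\max_j|\zeta_j|>a^{-1/2}$, set $\vartheta=0$ instead.

In normal coordinates we have $\partial_tz=-L\bt+O(L|z|^2)$, $\nabla z^i=\mathsf e\,e_i+O(|z|^2)$ and $\nabla^2z^i=O(|z|)$. By the Gauss lemma, $\frac12\nabla|z|^2$ is exactly the radial field. Put $d\hat W=Q^{-1}dW$. Then for $t<\vartheta$,
\begin{equation}\label{e:dz}
dz=\big(\Id+O(|z|^2)\big)d\hat W+\big(a\zeta-az+O(L|z|^2+|z|)\big)dt .
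\end{equation}
Since $a/L\to\infty$, the drift of $|z|^{2p}$ is at most $-c_pa|z|^{2p}+C_pa^{1-p}$. Hence
\[
E\big[|z_t|^{2p};\,t<\vartheta\big]\leq C_pa^{-p},\qquad E|z_\vartheta|^{2p}\leq C_pa^{1-p}.
\]
So the probability that $\vartheta<S$ decays faster than any power of $k$. All quantities in the lemma are $\lesssim$ some power of $k$, so it suffices to estimate them on $\{t<\vartheta\}$. The bound for $z_t$ follows, and \eqref{e:uH} follows from the expansions above.

Let $\omega_0\,dt+\omega_i\,dz^i$ be the connection form of the frame $\mathsf e$ in the coordinates $(t,z)$. In radial gauge,
\[
\omega_0=L\,R^c(z,\bt)+O(L|z|^2),\qquad\omega_i=\tfrac12R^c(z,e_i)+O(|z|^2),\qquad z^i\omega_i=0 .
\]
We have $dQ=Q\circ d\Lambda$, where $d\Lambda=\omega_0\,dt+\omega_i\circ dz^i$. Note that $L|z|^2\lesssim k^{-1/3}$ and $a|\zeta||z|\lesssim k^{5/6}a^{-1/2}$. Thus \eqref{e:dz} gives
\[
d\Lambda=L\,R^c(z,\bt)\,dt+\mathcal O(a^{-1/2})\,d\hat W+\mathcal O(k^{-1/3})\,dt .
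\]

To average the first term, define
\[
B_t(v)=\int_0^\infty e^{-as}R^c_{t+s}(v,\bt_{t+s})\,ds .
\]
Then $|B|\leq C/a$ and $\dot B=aB-R^c(\cdot,\bt)$. Moreover $aB$ is periodic, with period $\ell/L$ and mean $\Omega$. Put
\[
\Xi_t=-L\,B_t(z_t)+L\int_0^t(aB_s-\Omega)(\zeta(s))\,ds .
\]
The integral over each full period vanishes, so the second term is $O(|\zeta(t)|)$. Hence $\Xi\lesssim k^{-1/3}a^{-1/2}$. By \eqref{e:dz},
\[
d\Lambda-d\Xi-L\,\Omega(\zeta)\,dt=\mathcal O(k^{-1/3})\,d\hat W+\mathcal O(k^{-1/3})\,dt .
\]

The drift of $\Lambda$ and the matrix $L\Omega(\zeta)$ are $\lesssim La^{-1/2}$, so their products with $\Xi$ are $\lesssim k^{-2/3}$. The Ito formula therefore shows that $\Upsilon=Q(\Id-\Xi)\bar Q^{-1}$ satisfies
\[
d\Upsilon=\mathcal O(k^{-1/3})\,d\hat W+\mathcal O(k^{-1/3})\,dt .
\]
Consequently $\Upsilon_t-\Upsilon_s\lesssim k^{-1/3}|t-s|^{1/2}$. We also have $\Upsilon_0=\Id$ and $|\bar Q_t-\bar Q_{t_j}|\leq C\lambda L|\zeta_j|\lesssim k^{-1/2}$. The remaining estimates follow.
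\end{proof}

\subsection{The information estimate}

The vectors
\[
\mathsf s_i=\partial_{\zeta_i}\log\big(G^\zeta\pi(\zeta)\big)=a\int_{t_i}^{t_{i+1}}\big(Q_t^{-1}+\mathcal O(1/a)\big)dW-L\sqrt\lambda\,K^{1/2}\xi_i
\]
satisfy $E[\mathsf s_i\,|\,X]=0$. For $s\in[t_j,t_{j+1})$ put $\Theta_s=\sum_{i<j}Q_{t_i}\mathsf s_i$. Since $Q$ depends only on $X$, also $E[\Theta_s\,|\,X]=0$.

We have $\nabla_s^\p\log G=E[\nabla_s^\p\log G^\zeta\,|\,X]$, and $\int|\nabla_s^\circ\Phi|^2ds$ is the minimum of $\int|\nabla_s^\p\Phi-v|^2ds$ over $v\in\R^n$. We choose $v=E[\varpi\,|\,X]+Le_1$. Then \eqref{e:score} and Jensen's inequality give
\begin{equation}\label{e:I}
I\leq E\int_0^S|\eta_s-\Theta_s-Le_1|^2ds+Ca .
\end{equation}
The last term accounts for the interval $(S,1)$, and it is $o(L^2)$.

We now estimate $\eta_s-\Theta_s$ for $s\in[t_j,t_{j+1})$ using Lemma \ref{l:frame}. All errors are measured in $L^2$ and are uniform in $s$.

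\begin{itemize}
\item The stochastic integrals in $\eta_s-\Theta_s$ add up to
\[
a\sum_{i<j}\int_{t_i}^{t_{i+1}}\big(\Id-Q_{t_i}Q_t^{-1}\big)dW+a(W_s-W_{t_j})+\mathcal O(a^{1/2}).
\]
By the Ito isometry this has norm at most $Cak^{-1/2}$, which is $o(L)$.

\item The vector $\xi_i$ is independent of $\xi_0,\dots,\xi_{i-1}$ and of $X|_{[0,t_i]}$. So the terms of the sum $L\sqrt\lambda\sum_{i<j}(Q_{t_i}-\bar Q_{t_i})K^{1/2}\xi_i$ are orthogonal, and the sum has norm at most $CLk^{-1/3}$.

\item By \eqref{e:uH}, and since each block consists of whole periods,
\[
u_s=L\,\bar Q_{t_j}\bt_s+o(L),\qquad\int_0^s\Ric(u)\,dt=L\lambda\sum_{i<j}\bar Q_{t_i}\,\overline{\Ric(\bt)}+o(L).
\]
\end{itemize}
Altogether,
\begin{equation}\label{e:eta}
L^{-1}(\eta_s-\Theta_s)=\bar Q_{t_j}(\bt_s-e_1)+Y_j+o(1),
\end{equation}
where
\[
Y_j=\bar Q_{t_j}e_1+\sum_{i<j}\bar Q_{t_i}\Big(\sqrt\lambda\,K^{1/2}\xi_i-\tfrac\lambda2\,\overline{\Ric(\bt)}\Big).
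\]

It remains to show that $Y_j$ stays close to $Y_0=e_1$. Define the matrix $J$ by $Jv=\Omega(v)e_1$. Since $\bar Q_{t_{i+1}}=\bar Q_{t_i}\exp\big(\sqrt\lambda\,\Omega(K^{-1/2}\xi_i)\big)$, we have
\begin{multline*}
\bar Q_{t_i}^{-1}(Y_{i+1}-Y_i)=\sqrt\lambda\,(J+K)K^{-1/2}\xi_i\\
+\tfrac\lambda2\Big(\Omega(K^{-1/2}\xi_i)\,JK^{-1/2}\xi_i-\overline{\Ric(\bt)}\Big)+\mathcal O(\lambda^{3/2}).
\end{multline*}
By \eqref{e:loop}, $|J+K-\eps\,\Id|\leq C_M\eps^2$. So the right hand side has variance at most $\lambda(C_M\eps+o(1))$. Since $-\overline{\Ric(\bt)}=\sum_l\Omega(e_l)e_l$, its mean is
\[
\tfrac\lambda2\sum_l\Omega(e_l)(J+K)K^{-1}e_l+O(\lambda^{3/2}).
\]
Up to an error of size $C_M\eps$, the last sum equals
\[
\Omega(e_1)e_1+\frac{\eps}{\eps+\kappa}\sum_{l\geq2}\Omega(e_l)e_l .
\]
By \eqref{e:loop} we have $|\Omega(e_1)e_1|\leq\eps^2$ and $|\sum_{l\geq2}\Omega(e_l)e_l-(n-1)\kappa e_1|\leq2\eps^2$. So this expression has size at most $C_M\eps$ as well.

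The Doob decomposition of $Y_j$ now gives $E|Y_j-e_1|^2\leq C_M\eps+o(1)$ for all $j<k$. Also $\int_0^S|\bt_s-e_1|^2ds\leq2\eps^2$. With \eqref{e:I} and \eqref{e:eta} this proves the second estimate in \eqref{e:goal}.

\subsection{The entropy estimate}

Let $\alpha_t=L\,\nabla\langle\bt_t,z(t,\cdot)\rangle(X_t)$, which is bounded and does not depend on $\zeta$. Put
\[
\Psi=\int_0^{1/2}\langle\alpha,db\rangle-\tfrac12\int_0^{1/2}|\alpha|^2dt .
\]
Then $E^\Gamma[e^\Psi]=1$. Since $\mu$ has bounded density on $\Sigma_{1/2}$, we get $\int e^\Psi d\mu\leq C_M$. By Lemma \ref{l:frame}, both $\alpha$ and $u$ equal $LQ\bt+\mathcal O(a^{1/2})$. The variational formula for the entropy gives
\[
\cH\geq E[\Psi]-\log\int e^\Psi d\mu\geq\tfrac12L^2\int_0^{1/2}|\bt_t|^2dt-o(L^2).
\]
By \eqref{e:loop}, the right hand side is at least $L^2/5$ if $\eps$ is small and $k$ is large. This proves \eqref{e:goal}, and finishes the proof of Theorem \ref{t:char}. \qed

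\begin{thebibliography}{CLW11}
\small
\bibitem[Aid98]{Aida98} S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, J. Funct. Anal. 158 (1998).
\bibitem[Aid00a]{Aida00} S. Aida, Logarithmic derivatives of heat kernels and logarithmic Sobolev inequalities with unbounded diffusion coefficients on loop spaces, J. Funct. Anal. 174 (2000).
\bibitem[Aid00b]{Aida00b} S. Aida, On the irreducibility of Dirichlet forms on domains in infinite dimensional spaces, Osaka J. Math. 37 (2000).
\bibitem[AE95]{AE} S. Aida and K. D. Elworthy, Differential calculus on path and loop spaces I. Logarithmic Sobolev inequalities on path spaces, C. R. Acad. Sci. Paris 321 (1995).
\bibitem[Amb57]{Ambrose} W. Ambrose, A theorem of Myers, Duke Math. J. 24 (1957).
\bibitem[CHL97]{CHL} M. Capitaine, E. Hsu and M. Ledoux, Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces, Electron. Comm. Probab. 2 (1997).
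\bibitem[CLW10]{CLW10} X. Chen, X.-M. Li and B. Wu, A Poincar\'e inequality on loop spaces, J. Funct. Anal. 259 (2010).
\bibitem[CLW11]{CLW11} X. Chen, X.-M. Li and B. Wu, A concrete estimate for the weak Poincar\'e inequality on loop space, Probab. Theory Related Fields 151 (2011).
\bibitem[Dri92]{Driver} B. Driver, A Cameron--Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold, J. Funct. Anal. 110 (1992).
\bibitem[DR92]{DR} B. Driver and M. R\"ockner, Construction of diffusions on path and loop spaces of compact Riemannian manifolds, C. R. Acad. Sci. Paris 315 (1992).
\bibitem[Ebe02]{Eberle} A. Eberle, Absence of spectral gaps on a class of loop spaces, J. Math. Pures Appl. 81 (2002).
\bibitem[Fan94]{Fang} S. Fang, In\'egalit\'e du type de Poincar\'e sur l'espace des chemins riemanniens, C. R. Acad. Sci. Paris 318 (1994).
\bibitem[F\"ol85]{Follmer} H. F\"ollmer, An entropy approach to the time reversal of diffusion processes, in Stochastic Differential Systems, Springer, 1985.
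\bibitem[GM98]{GM} F.-Z. Gong and Z.-M. Ma, The log-Sobolev inequality on loop space over a compact Riemannian manifold, J. Funct. Anal. 157 (1998).
\bibitem[Gro91]{Gross} L. Gross, Logarithmic Sobolev inequalities on loop groups, J. Funct. Anal. 102 (1991).
\bibitem[HKN22]{HKN} R. Haslhofer, E. Kopfer and A. Naber, Differential Harnack inequalities on path space, Adv. Math. 410 (2022).
\bibitem[HN18]{HN} R. Haslhofer and A. Naber, Ricci curvature and Bochner formulas for martingales, Comm. Pure Appl. Math. 71 (2018); arXiv:1608.04371.
\bibitem[Hsu97]{Hsu97} E. Hsu, Logarithmic Sobolev inequalities on path spaces over Riemannian manifolds, Comm. Math. Phys. 189 (1997).
\bibitem[Hsu02]{Hsu} E. Hsu, Stochastic Analysis on Manifolds, Amer. Math. Soc., 2002.
\bibitem[Hyp]{Hyp} Failure of the logarithmic Sobolev inequality on the hyperbolic loop space, preprint, arXiv:2612.36596.
\bibitem[Leh13]{Lehec} J. Lehec, Representation formula for the entropy and functional inequalities, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).
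\bibitem[Mic15]{Miclo} L. Miclo, On hyperboundedness and spectrum of Markov operators, Invent. Math. 200 (2015).
\bibitem[Nab13]{Naber} A. Naber, Characterizations of bounded Ricci curvature on smooth and nonsmooth spaces, arXiv:1306.6512.
\bibitem[Sph]{Sph} The logarithmic Sobolev inequality on the based loop space over a sphere, preprint, arXiv:2612.45752.
\bibitem[Wan14]{Wang} F.-Y. Wang, Criteria of spectral gap for Markov operators, J. Funct. Anal. 266 (2014).
\bibitem[Wil91]{Wilkins} D. R. Wilkins, On the length of loops generating holonomy groups, Bull. London Math. Soc. 23 (1991).
\end{thebibliography}

\end{document}
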